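\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title[Stein's conjecture and iterated maximal operators]{No iterate of the Kakeya maximal operator controls the disc multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the disc multiplier and $\M$ the maximal operator over all convex sets. We show that for every $k$ the estimate
$$\int |Sf|^2\,w\le C\int |f|^2\,\M^kw$$
is false. It remains false with a small power bump on the weight, in weak type, and for Bochner--Riesz means of small positive order. Thus Stein's conjecture, unlike that of Muckenhoupt and Wheeden, cannot be repaired by iterating the maximal operator. Moreover, the norm of $S$ on $L^2(w)$ can be exponential in a power of the $A_1$ constant of $w$ relative to $\M$.
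\end{abstract}

\maketitle

\section{Introduction and statement of main results}

The inequality of Fefferman and Stein \cite{FS} for the Hardy--Littlewood operator $M$,
$$\int (Mf)^2\,w\le C\int|f|^2\,Mw,$$
holds for every weight $w$. It suggested a principle: a singular operator should be controlled, for arbitrary weights, by the maximal operator that shares its geometry. Two conjectures of the 1970s express this principle.

The first, due to Muckenhoupt and Wheeden, asserted that the Hilbert transform maps $L^1(Mw)$ to $L^{1,\infty}(w)$. Reguera and Thiele \cite{RT} disproved it, building on \cite{R}. The principle survived, because the failure is slight. The estimate holds with $M^2=M\circ M$ in place of $M$ \cite{P}, and the exact Orlicz threshold is $L\log\log L$ \cite{CLO,RR}. The dependence on the $A_1$ constant, which \cite{RT} left open, exceeds linear growth by only a logarithm \cite{LOP,LNO}.

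This paper is about the second conjecture. On $\R^N$, $N\ge2$, let $S^\delta$ be the Fourier multiplier with symbol $(1-|\eta|^2)_+^\delta$, so that $S=S^0$ is the disc or ball multiplier. Let
$$\M w(z)=\sup_{E\ni z}\frac1{|E|}\int_E w,$$
where $E$ runs over all bounded open convex sets. This operator dominates the Kakeya and Nikodym maximal operators of every eccentricity. Stein \cite{St} asked whether
\begin{equation}\label{stein}
\int|S^\delta f|^2\,w\le C\int|f|^2\,\mathcal Nw
\end{equation}
holds with $\mathcal N$ some variant of $\M$. Some variant is needed, since $S$ contains the Hilbert transform as a limit, and on $L^2$ the latter already requires $M^3$ \cite{P}. One customary choice is $(\M w^s)^{1/s}$ with arbitrary $s>1$, which works for radial weights \cite{CRS}. The other is a finite composition of maximal operators, as in the analogues proved in \cite{BCSV,BB}. Inequalities with larger operators $\mathcal N$ are in \cite{CS}. We show that both choices fail, even in combination.

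\begin{theorem}\label{main}
Let $N\ge2$ and $k\ge1$. There are $s>1$ and $\delta_0>0$ such that for each $C>0$ one can find a continuous weight $w$, bounded above and below, and a function $f\in C_c^\infty(\R^N)$ with
$$\|S^\delta f\|_{L^{2,\infty}(w)}^2> C\int|f|^2\,\big(\M^k(w^s)\big)^{1/s}\qquad\text{for all }0\le\delta\le\delta_0 .$$
\end{theorem}

Here $\|F\|_{L^{2,\infty}(w)}^2=\sup_{y>0}y^2\,w\{|F|>y\}\le\int|F|^2w$. By Jensen's inequality the theorem excludes $\mathcal N=\M^k$. It also excludes every finite composition of maximal operators over families of convex sets, with or without logarithmic bumps.

The $A_1$ question has an equally strong negative answer.

\begin{theorem}\label{a1}
Let $N\ge 2$. There is $c>0$ such that for every large $B$ there is a weight $w$ with $\M w\le Bw$ and
$$\|S\|_{L^2(w)\to L^{2,\infty}(w)}\ge\exp(cB^{1/18}).$$
\end{theorem}

In particular, no power of the $A_1$ or $A_2$ constant, taken over rectangles of all orientations, bounds the norm of $S$ on $L^2(w)$.

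The closest earlier work concerns the Fourier extension operator. Cairo \cite{Ca} disproved the Mizohata--Takeuchi conjecture, and with it Stein's conjecture for that operator, by a logarithmic factor. Power losses were then obtained for certain $C^k$ hypersurfaces in \cite{CZ} and for smooth hypersurfaces in \cite{C6}. In view of \cite{C6}, we claim no novelty for the case $k=1$ of Theorem \ref{main}.

Those results concern a single line integral of the weight, and iteration changes the problem. If $E$ consists of evenly spread unit discs with density $\epsilon$ in a planar region, then $\M1_E\gtrsim\epsilon^{1/2}$ throughout that region. So a second application of $\M$ can absorb a large power loss. To our knowledge, \eqref{stein} with an arbitrary finite number of iterates had not been disproved.

Both theorems follow from one proposition, as we show in Section \ref{deduce}.

\begin{proposition}\label{prop}
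Let $N\ge2$. There are constants $c,C_0,n_0>0$ and an infinite set $\mathcal D$ of positive integers, containing $1$, with the following property. Let $n\ge n_0$ be an integer, $d\in\mathcal D$, and $L=(C_0n^2)^d$. Then there are a continuous weight $w$ on $\R^N$ with
$$1\le w\le L^{n^2},\qquad \M w\le L^9w,$$
and a nonzero $f\in C_c^\infty(\R^N)$ such that for all $0\le\delta\le1$
$$\|S^\delta f\|_{L^{2,\infty}(w)}\ge c\,2^{nd}L^{-5^n\delta}\,\|f\|_{L^2(w)} .$$
\end{proposition}

At a single scale we borrow two ideas. Subset sums of points on a curve give a large constant gain, as in \cite{Ca}. Number fields of degree $d$ and bounded root discriminant raise this gain to the power $d$, a device known from the disproof of the unit distance conjecture, see \cite{UD}. The passage from the disc to a half plane goes back to Meyer's lemma in \cite{F}.

The new step is to stack $n$ scales so that the gains multiply while the $A_1$ constants do not. The curvature of the parabola couples every pair of scales, and so our weight has a factor for each pair. We order the scales so that, on any segment, all but three of these factors are either frozen or average out.

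\section{Proof of Proposition \ref{prop}}

We write $e(y)=e^{2\pi iy}$ and $\gamma(\xi)=(\xi,\xi^2)$. Constants $c,C$ depend only on $N$, and $n$ is assumed large.

\subsection*{The frequencies}

We use one theorem from number theory \cite{GS,Ma}: \emph{there is $D\ge1$ such that totally real number fields of degree $d$ and discriminant at most $D^{2d}$ exist for infinitely many $d$.} Let $\mathcal D$ be the set of these degrees. It contains $1$, and Theorem \ref{a1} needs only the field $\mathbb Q$.

Fix such a field $K\subset\R$, with ring of integers $\OO$. Its $d$ embeddings $\sigma:K\to\R$ identify $\OO$ with a lattice in $\R^d$ of covolume at most $D^d$. Call $\max_\sigma|\sigma\xi|$ the \emph{height} of $\xi$. A nonzero $\xi\in\OO$ satisfies $\prod_\sigma|\sigma\xi|\ge1$, which has two consequences.
\begin{itemize}
\item[(N1)] If $0\ne\xi\in\OO$ has height at most $y$, then $y^{-d}\le|\xi|\le y$.
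\item[(N2)] An axis parallel cube of side $y$ in $\R^d$ contains at most $(y+1)^d$ points of $\OO$, because distinct points differ by at least $1$ in some coordinate.
\end{itemize}

Fix an integer $m\ge2^{13}D$. The first lemma does not involve $n$ or $K$.

\begin{lemma}\label{plane}
There are a set $A$ of $m$ real numbers at mutual distances greater than $1$, a number $X\ge1+\operatorname{diam}A$, and compact sets $Y_a\subset[-X,X]^2$ of positive area, $a\in A$, such that:
\begin{itemize}
\item[(a)] $|Y_a\cap(Y_a-\gamma(\xi))|\ge|Y_a|/8$ whenever $\operatorname{dist}(\xi,A-a)\le1$;
\item[(b)] for every line $\ell$, the first coordinates of the points of $\ell\cap Y_a$ lie in two intervals of length $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with a set $A$ of $m$ algebraically independent numbers. For $a\in A$, let $b_1,\dots,b_{m-1}$ be the nonzero elements of $A-a$, and let $V_a$ be the set of subset sums of the points $\gamma(b_i)$. If $v,v'\in\mathbb Z^{m-1}$ are linearly independent, then
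$$\det\Big(\sum_iv_i\gamma(b_i),\sum_iv'_i\gamma(b_i)\Big)=\sum_{i,j}(v_iv'_j-v'_iv_j)\,b_ib_j^2\ne0 .$$
No three vertices of a cube are collinear. Hence the subset sums are distinct and no three are collinear.

Now multiply $A$ by a large number $T$. This applies the map $(x,y)\mapsto(Tx,T^2y)$ to each $V_a$. For the dilated set put $X_0=1+\operatorname{diam}A$, $\Pi=[0,2]\times[0,4X_0]$ and $Y_a=V_a+\Pi$. The preimage of $\Pi$ under the above map has diameter $O(1/T)$. So for large $T$ the rectangles $v+\Pi$, $v\in V_a$, are disjoint and no line meets three of them. This gives (b).

Let $|\xi-b|\le1$ with $b\in A-a$. At least half of the points $v\in V_a$ satisfy $v+\gamma(b)\in V_a$. Also $\gamma(\xi)-\gamma(b)\in[-1,1]\times[-2X_0,2X_0]$. So for each such $v$, translation by $\gamma(\xi)$ takes at least a quarter of $v+\Pi$ into $Y_a$. This gives (a). Finally choose $X$ large enough.
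\end{proof}

Set
$$J=2nX^2,\qquad L=(8J^2)^d,\qquad \kappa=16^{-nd}.$$
Thus $C_0=32X^4$, $L\ge32n^2$ and $\kappa\ge L^{-n}$. Let $I$ be the set of pairs $(j,l)$ with $1\le j\le l\le n$, in lexicographic order, and let $r=\#I=n(n+1)/2$. The index $(j,l)$ lies in \emph{row} $j$, and it is \emph{diagonal} if $j=l$.

\begin{lemma}\label{sets}
There are nonempty finite sets $\Xi\subset\OO$ and $Q_{jl}\subset\OO^2$, $(j,l)\in I$, with $Q_{jl}\subset\{0\}\times\OO$ for $j<l$, that have the following properties. Let $Q=\prod_IQ_{jl}$, and let $G\subset(\OO^2)^I$ consist of the points $\omega$ with
$$\omega_{jj}=(\xi_j,\xi_j^2),\qquad\omega_{jl}=(0,2\xi_j\xi_l)\quad(j<l),\qquad \xi_1,\dots,\xi_n\in\Xi .$$
\begin{itemize}
\item[(i)] $\#G\ge2^{13nd}$, and all entries of elements of $G$ and of $Q-Q$ have height at most $J$.
\item[(ii)] A nonvertical line in $\R^2$ contains at most $6^d$ points of $Q_{jj}$.
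\item[(iii)] $\#\{(q,\omega)\in Q\times G:\ q+\omega\in Q\}\ge\kappa\,\#G\,\#Q$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $(A+[0,1))^d$ has volume $m^d$. So some translate of it contains at least $(m/D)^d\ge2^{13d}$ points of $\OO$. Subtract one of these points from all of them, and call the resulting set $\Xi$. Then there are $a_\sigma\in A$ with $\operatorname{dist}(\sigma\xi,A-a_\sigma)\le1$ for all $\xi\in\Xi$ and all $\sigma$. In particular the elements of $\Xi$ have height at most $X$.

Let $Y=\prod_\sigma Y_{a_\sigma}$, a subset of the space $(\R^2)^d$ in which $\OO^2$ is a lattice. Let $Z=[0,J]^d$, regarded as a subset of the span of $\{0\}\times\OO$. Consider
$$\Omega=Y^n\times Z^{r-n},\qquad \mathcal L=(\OO^2)^n\times(\{0\}\times\OO)^{r-n},$$
where the first $n$ factors belong to the diagonal indices. Each $2\xi_j\xi_l$ has height at most $J/n$. So by Lemma \ref{plane}(a), every $\omega\in G$ satisfies
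$$|\Omega\cap(\Omega-\omega)|\ge8^{-nd}(1-1/n)^{dn(n-1)/2}|\Omega|\ge\kappa|\Omega| .$$
Take $Q=\mathcal L\cap(\Omega+y)$, and integrate in $y$ over a fundamental domain of $\mathcal L$. The left side of (iii) has integral $\sum_\omega|\Omega\cap(\Omega-\omega)|$, and the right side has integral $\kappa\,\#G\,|\Omega|$. Hence (iii) holds for some $y$ with $Q\neq\emptyset$. This $Q$ is a product set, and (i) holds.

A nonvertical line through two points of $\OO^2$ has an equation $\mu=v\lambda+\mu_0$ with $v,\mu_0\in K$. Apply each $\sigma$ to this equation and use Lemma \ref{plane}(b). For the points $(\lambda,\mu)\in Q_{jj}$ on the line, the vector $(\sigma\lambda)_\sigma$ is confined to $2^d$ cubes of side $2$. Now (N2) gives (ii).
\end{proof}

By (i) and (N2) we also have $\#Q_{jl}\le(J+1)^{2d}\le L-1$ and $\#G\le L^n$.

\subsection*{The weight}

For $(x,t)\in\R^2$ define
$$p_{jl}(x,t)=\frac1{\#Q_{jl}}\Big|\sum_{(\lambda,\mu)\in Q_{jl}}e(\lambda x+\mu t)\Big|^2 .$$
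Put $w_{jj}=8^{-d}(1+p_{jj})$, and $w_{jl}=p_{jl}$ for $j<l$. Let $\bar w_{jl}$ be the mean value of $w_{jl}$ in $x$, that is, the sum of its terms with $\lambda=0$. We call the trigonometric polynomials $w_{jl}$ and $\bar w_{jl}$ \emph{factors}. They have the following properties.
\begin{itemize}
\item[(F1)] Every factor is nonnegative. Diagonal factors are at least $1/L$, and the others do not depend on $x$.
\item[(F2)] The frequencies lie in $\OO^2$ and have entries of height at most $J$. The coefficients are nonnegative, with sum at most $L$.
\item[(F3)] The coefficients on any nonvertical line have sum at most $1$.
\end{itemize}
For (F3), note that the coefficients of $p_{jl}$ on a line $\ell$ add up to the average of $\#(Q_{jl}\cap(q+\ell))$ over $q\in Q_{jl}$. For nonvertical $\ell$ this is at most $6^d$ if $j=l$, and at most $1$ if $j<l$.

The scales are
$$\Lambda=L^{4n^2},\qquad\alpha_n=\Lambda^{-2},\qquad\alpha_j=\alpha_{j+1}^4\quad(1\le j<n).$$
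The sequence $(\alpha_j)$ increases with consecutive ratios at least $\Lambda$. So does the sequence $(\alpha_j\alpha_l)_{(j,l)\in I}$. Let $(\beta_i)$ be either sequence, and let $y_1,\dots,y_i\in\OO$ have height at most $8J^2$. By (N1),
\begin{equation}\label{sep}
y_i\ne0\quad\Longrightarrow\quad|y_1\beta_1+\dots+y_i\beta_i|\ge\frac{\beta_i}L-\frac{n^2L\beta_i}\Lambda\ge\frac{\beta_i}{2L}.
\end{equation}

For $0\le a\le n$, let $w^a_{jl}=w_{jl}$ if $j\le a$ and $w^a_{jl}=\bar w_{jl}$ if $j>a$. For $0\le b\le r$, let $I_b$ consist of the first $b$ elements of $I$. Define
$$W_{a,b}(x,t)=\prod_{(j,l)\in I_b}w^a_{jl}(\alpha_jx,\alpha_j\alpha_lt),\qquad W=\sum_{a=0}^n\sum_{b=0}^rW_{a,b}.$$
There are at most $L^2$ summands, and $W_{a,0}=1$. Hence $1\le W\le L^{r+2}$. The essential point of the next lemma is that its exponent does not depend on $n$.

\begin{lemma}\label{segment}
For all $z\in\R^2$ and $u=(u_1,u_2)\in\R^2$,
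$$\int_0^1W(z+\tau u)\,d\tau\le L^8\,W(z).$$
If $|u_2|\ge\alpha_1^{-2}$, the integral is at most $L^8$.
\end{lemma}

We first finish the proof of the proposition, assuming this lemma.

Write points of $\R^N$ as $z=(x,t,z')$, and regard functions of $(x,t)$ as functions of $z$. Let $\phi$ equal $0$ on $(-\infty,-1]$, equal $1$ on $[0,\infty)$, and be linear in between. Put
$$R=\Lambda\alpha_1^{-2}=\Lambda^{4^n+1},\qquad w(z)=1+\phi(t/R)\,W(x,t).$$
Then $1\le w\le L^{n^2}$. We claim that
\begin{equation}\label{wseg}
\int_0^1w(z+\tau u)\,d\tau\le2L^8w(z)\qquad(z,u\in\R^N).
\end{equation}
If $|u_2|\ge\alpha_1^{-2}$, this follows from the second part of Lemma \ref{segment}. Otherwise $\phi(t/R)$ varies by at most $1/\Lambda$ along the segment. Since $W\le\Lambda$, we get $w(z+\tau u)\le2+\phi(t/R)W(z+\tau u)$, and the first part applies.

Let $E\ni z$ be bounded, open and convex, with radial function $\rho$ about $z$. Polar coordinates and \eqref{wseg} give
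$$\int_Ew\le\int_{S^{N-1}}\rho(\theta)^N\int_0^1w(z+\tau\rho(\theta)\theta)\,d\tau\,d\theta\le2NL^8|E|\,w(z).$$
Thus $\M w\le L^9w$.

\subsection*{The test function}

For $q=((\lambda_{jl},\mu_{jl}))\in\mathcal L$ put
$$\pi(q)=\Big(\sum_j\lambda_{jj}\alpha_j,\ \sum_{(j,l)\in I}\mu_{jl}\alpha_j\alpha_l\Big).$$
For $\omega\in G$ this point lies on the parabola. Indeed $\pi(\omega)=\gamma(\xi)$ with $\xi=\sum_j\xi_j\alpha_j$, and $|\xi|\le1/\Lambda$. Define
$$g(x,t)=\sum_{\omega\in G}e\big(\pi(\omega)\cdot(x,t)\big),\qquad p(x,t)=\frac1{\#Q}\Big|\sum_{q\in Q}e\big(\pi(q)\cdot(x,t)\big)\Big|^2 .$$
Since $Q$ is a product set,
\begin{equation}\label{pW}
p=\prod_{(j,l)\in I}p_{jl}(\alpha_jx,\alpha_j\alpha_lt)\le8^{nd}W_{n,r}\le8^{nd}W .
\end{equation}

If $0\ne q\in\mathcal L$ has entries of height at most $2J$, then by \eqref{sep} some coordinate of $\pi(q)$ has modulus at least $\alpha_1^2/(2L)$. The average of $e(\pi(q)\cdot(x,t))$ over an axis parallel cube of side $R$ then has modulus at most $2L/\Lambda$. The constant terms of $p$ and $|g|^2$ are therefore $1$ and $\#G$. That of $gp$ is at least $\kappa\,\#G$, by Lemma \ref{sets}(iii). The sums of all coefficients of these three polynomials are at most $L^r$, $L^n\#G$ and $L^r\#G$. So on every such cube
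\begin{equation}\label{avgs}
\avg p\le2,\qquad\avg|g|^2\le2\,\#G,\qquad\avg(|g|p)\ge\kappa\,\#G/2 .
\end{equation}

Next we rescale the ball. Let $P\zeta=(\zeta_1/R,-\zeta_2/(2R^2),\zeta'/R)$, and let $e_2$ be the second unit vector. Then
$$1-|e_2+P\zeta|^2=R^{-2}\varrho(\zeta),\qquad\varrho(\zeta)=\zeta_2-\zeta_1^2-|\zeta'|^2-\frac{\zeta_2^2}{4R^2}.$$
Let $T$ be the multiplier with symbol $\varrho_+^\delta$. For $\tilde f(z)=e(t)f(Pz)$ we have
\begin{equation}\label{conj}
S^\delta\tilde f(z)=R^{-2\delta}e(t)\,(Tf)(Pz).
\end{equation}
The weight $w\circ P$ satisfies the same two bounds as $w$, because linear maps preserve convexity. So it suffices to test $T$ against $w$.

Fix $\psi(z)=\psi_0(t)\psi_1(x,z')\in C_c^\infty(\R^N)$. Here $\psi_0\ge0$ has integral $1$ and support in $[-2,-1]$, and $\psi_1=1$ on $[0,1]^{N-1}$. Put
$$f(z)=g(x,t)\,\psi(z/R).$$
On the support of $f$ we have $w=1$, so \eqref{avgs} gives
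\begin{equation}\label{fnorm}
\|f\|_{L^2(w)}^2\le C\,\#G\,R^N .
\end{equation}

Let $T_0$ be the multiplier with symbol $(\zeta_2)_+^\delta$. It acts in the variable $t$, and away from the origin its kernel is $\Gamma(1+\delta)(-2\pi it)^{-1-\delta}$. This kernel has constant argument for $t>0$. Hence $|T_0\psi|\ge c$ on $[0,1]^N$, uniformly in $\delta\in[0,1]$.

For $|\xi|\le1/\Lambda$ write $R\varrho\big((\xi,\xi^2,0)+\zeta/R\big)=\zeta_2+\varepsilon(\zeta)$. Then
$$|\varepsilon(\zeta)|=\Big|2\xi\zeta_1+\frac{\zeta_1^2+|\zeta'|^2}R+\frac{(\xi^2+\zeta_2/R)^2}{4R}\Big|\le\frac{2(1+|\zeta|)^2}\Lambda .$$
Separating the cases $|\varepsilon|\ge|y|/2$ and $|\varepsilon|<|y|/2$, one finds for $y\ne0$ and $0\le\delta\le1$ that
$$|(y+\varepsilon)_+^\delta-y_+^\delta|\le2(1+|y|+|\varepsilon|)\,|\varepsilon/y|^{1/2}.$$
Take $y=\zeta_2$ and integrate against the rapidly decreasing function $|\widehat\psi(\zeta)|$. The result is at most $C\Lambda^{-1/2}$. Applying this to each frequency of $g$, we obtain
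$$\big|R^\delta\,Tf(z)-g(x,t)\,(T_0\psi)(z/R)\big|\le C\,\#G\,\Lambda^{-1/2}\qquad(z\in\R^N).$$
Since $\Lambda^{-1/2}=L^{-2n^2}$ and $\kappa\ge L^{-n}$, it follows from \eqref{avgs} that
$$\int_{[0,R]^N}|Tf|\,p\ge c\,R^{-\delta}\kappa\,\#G\,R^N .$$

Any finite measure $\nu$ satisfies $\int|F|\,d\nu\le2\|\nu\|^{1/2}\|F\|_{L^{2,\infty}(\nu)}$. On $[0,R]^N$ we have $p\le8^{nd}w$ by \eqref{pW}. Thus the last integral is at most $C\,8^{nd/2}R^{N/2}\|Tf\|_{L^{2,\infty}(w)}$. With \eqref{fnorm} and Lemma \ref{sets}(i) this yields
$$\frac{\|Tf\|_{L^{2,\infty}(w)}}{\|f\|_{L^2(w)}}\ge c\,R^{-\delta}\kappa\,8^{-nd/2}(\#G)^{1/2}\ge c\,R^{-\delta}2^{nd}.$$
By \eqref{conj}, the corresponding ratio for $S^\delta$, $\tilde f$ and $w\circ P$ is at least $cR^{-3\delta}2^{nd}$. Finally, $R^3\le L^{5^n}$ for large $n$. This proves Proposition \ref{prop}, subject to Lemma \ref{segment}.

\subsection*{Proof of Lemma \ref{segment}}

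Fix $z=(x,t)$, $u$, and one summand $W_{a,b}$. Put $U=\max(1,|u_2|)$.

\smallskip
\emph{Step 1: classifying the indices.} Let $h\in\{0,\dots,n\}$ be the number of $j$ with $\alpha_j|u_1|\le\Lambda U$. Using $\alpha_j=\alpha_{j+1}^4$ and $\alpha_{j+1}\le\Lambda^{-2}$, we get
\begin{align}
\alpha_j|u_1|&>\Lambda U&&\text{for }j>h,\label{above}\\
\alpha_j|u_1|&\le\alpha_{j+1}^3\Lambda U\le\alpha_{j+1}^2U/\Lambda&&\text{for }j<h.\label{below}
\end{align}
Call $(j,l)\in I$ \emph{slow} if $\alpha_j\alpha_lU\le1/\Lambda$, and \emph{fast} if $\alpha_j\alpha_lU\ge\Lambda$. The slow indices form an initial segment of $I$, and the fast ones form a final segment. Consecutive values of $\alpha_j\alpha_l$ in fact have ratio at least $\Lambda^6$, so at most one index is neither slow nor fast. If a fast index exists, then $U=|u_2|$.

We call the following indices \emph{exceptional}, when they exist: the index that is neither slow nor fast, the last slow diagonal index of $I$, and $(h,h)$. Delete their factors from $W_{a,b}$. By (F2) this costs a factor of at most $L^3$.

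\smallskip
\emph{Step 2: freezing the slow variables.} Evaluate the remaining factors at $z+\tau u$, $0\le\tau\le1$. The second argument of every slow factor moves by at most $1/\Lambda$. If $(j,j)$ is slow and not exceptional, then $(j+1,j+1)$ is slow too. If moreover $j<h$, then by \eqref{below} the first argument of this factor also moves by at most $1/\Lambda$.

Replace all these arguments by their values at $\tau=0$, and call the resulting product $F(\tau)$. It is a trigonometric polynomial in $\tau$, nonnegative on all of $\R$. By (F2), each factor is at most $L$ and has partial derivatives at most $2\pi L^2$. So freezing changes the product by at most $4\pi rL^{r+1}/\Lambda\le1$.

The function $\Psi(\tau)=\tau^{-2}\sin^2(\pi\tau/2)$ is at least $1$ on $[0,1]$. Its Fourier transform is bounded by $5$ and vanishes outside $[-1,1]$. We have shown that
\begin{equation}\label{fejer}
\int_0^1W_{a,b}(z+\tau u)\,d\tau\le L^3\Big(1+\int_\R F\Psi\Big).
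\end{equation}

\smallskip
\emph{Step 3: the rows above $h$.} Expand each factor of $F$ in its unfrozen variables, and multiply out. A term has frequency
$$\theta=\sum_{j=1}^n\theta_j,\qquad\theta_j=\alpha_j\Big(\lambda_ju_1+u_2\sum_{l\ge j}\mu_{jl}\alpha_l\Big).$$
Here $\lambda_j$ comes from the factor $(j,j)$ and $\mu_{jl}$ from the factor $(j,l)$. We set them equal to $0$ if the variable is frozen or the factor is absent. Only terms with $|\theta|\le1$ contribute to $\int F\Psi$.

Suppose that $\lambda_j\ne0$ for some $j>h$. Then \eqref{sep} and \eqref{above} give
$$|\theta|\ge\Lambda U/(2L)-n^2LU>1 .$$
Since the factor $(h,h)$ was deleted, every contributing term has $\lambda_j=0$ for all $j\ge h$. In particular, a slow diagonal factor with $j>h$ contributes only its mean $\bar w_{jj}$, evaluated at $\alpha_j^2t$.

All slow factors now come out of the integral as constants. Let $a'=\min(a,h)$, and let $b'$ be the number of slow indices in $I_b$. The product of these constants is $W_{a',b'}(z)$ with at most two diagonal factors missing. By (F1) it is at most $L^2W_{a',b'}(z)$. Hence
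\begin{equation}\label{mass}
\int_\R F\Psi\le5L^2\,W_{a',b'}(z)\,\Sigma .
\end{equation}
Here $\Sigma$ is the sum of the products of coefficients of the remaining fast factors, over all choices of frequencies with $|\theta|\le1$ and $\lambda_j=0$ for $j\ge h$.

\smallskip
\emph{Step 4: $\Sigma\le1$.} Fix a row $j$ that contains a fast index, and fix the frequencies in all rows after it. Call a choice of frequencies in row $j$ \emph{admissible} if some choice in the earlier rows completes it to a term of $\Sigma$. Its \emph{mass} is the product of its coefficients, where absent and slow factors count as the constant function $1$. We claim that the admissible choices have total mass at most $1$. Summing over the rows in the order $1,2,\dots,n$ then gives $\Sigma\le1$.

Suppose first that $(j,j)$ is not fast. Then $\theta_i=0$ for $i<j$, and $\lambda_j=0$. So the admissible values of $\theta_j$ lie in an interval of length $2$. Only fast indices occur in $\theta_j$, so by \eqref{sep} distinct choices give values at least $\Lambda/(2L)$ apart. There is thus at most one admissible choice, and its mass is at most $1$ by (F3).

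Suppose now that $(j,j)$ is fast, so that $1\le\alpha_j^2U/\Lambda$. For $i<j$ we have $\alpha_i\le\alpha_j^2/\Lambda$, and either $\lambda_i=0$ or \eqref{below} applies to $i$. Consequently
$$1+\sum_{i<j}|\theta_i|\le\big(1+n(n+1)L\big)\frac{\alpha_j^2U}\Lambda\le\frac{L^2\alpha_j^2U}{2\Lambda}.$$
So the admissible values of $\theta_j$ lie in an interval of length $L^2\alpha_j^2U/\Lambda$. Put $v=u_1/u_2$. The difference $(\lambda,\mu_j,\dots,\mu_n)$ of any two admissible choices has entries of height at most $2J$ and satisfies
\begin{equation}\label{near}
\Big|\lambda v+\sum_{l\ge j}\mu_l\alpha_l\Big|\le\frac{L^2\alpha_j}\Lambda .
\end{equation}
If $\lambda=0$, then \eqref{sep} forces all $\mu_l=0$. Hence an admissible choice is determined by its entry $\lambda_j$.

Let $(\lambda',\mu'_j,\dots,\mu'_n)$ be a second such difference. Eliminating $v$ from the two instances of \eqref{near} gives
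$$\Big|\sum_{l\ge j}(\lambda\mu'_l-\lambda'\mu_l)\alpha_l\Big|\le\frac{2L^3\alpha_j}\Lambda<\frac{\alpha_j}{2L}.$$
The coefficients on the left lie in $\OO$ and have height at most $8J^2$. By \eqref{sep} they all vanish, and in particular $\lambda\mu_j'=\lambda'\mu_j$. Thus the points $(\lambda_j,\mu_{jj})$ of the admissible choices are distinct and lie on one nonvertical line. By (F3), their coefficients in the diagonal factor have sum at most $1$, and each coefficient of the other factors is at most $1$. This proves the claim.

\smallskip
Combining \eqref{fejer}, \eqref{mass} and Step 4, we get
$$\int_0^1W_{a,b}(z+\tau u)\,d\tau\le L^3+5L^5W_{a',b'}(z)\le6L^5W(z).$$
Summing over the at most $L^2$ pairs $(a,b)$ gives the first assertion. If $|u_2|\ge\alpha_1^{-2}$, no index is slow. Then $b'=0$ and $W_{a',b'}=1$, which gives the second. Lemma \ref{segment} and Proposition \ref{prop} are proved. \qed

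\section{Remarks}

\subsection{More general multipliers}
The sphere entered only through the bound on $\varepsilon(\zeta)$. Let $\Phi\in C^3_c(\R^N)$ be real valued, with a regular zero at which the hypersurface $\{\Phi=0\}$ has a nonzero principal curvature. In suitable affine coordinates centered there,
$$\pm\Phi(\eta)=\eta_2-\eta_1^2-q(\eta')+O(|\eta_2||\eta|+|\eta|^3)$$
with a quadratic form $q$. The substitution $\eta=(\zeta_1/R^2,\zeta_2/R^4,\zeta'/R^2)$ leads to $|\varepsilon(\zeta)|\le C(1+|\zeta|)^3/\Lambda$. The argument then runs as before, with limiting symbol $(\pm\zeta_2)_+^\delta$ and with $R^{-5\delta}$ in place of $R^{-3\delta}$. So our results hold for the multipliers $\Phi_+^\delta$ as well.

\subsection{The weights in Theorems \ref{main} and \ref{a1}}\label{deduce}
For Theorem \ref{main}, fix $n\ge n_0$ so large that $4^n\ge2(C_0n^2)^{9k+3}$. Put $s=1+n^{-2}$ and $\delta_0=5^{-n}$. Take $w$ and $f$ from Proposition \ref{prop}. Since $1\le w\le L^{n^2}$, we have $w^s\le Lw$, and therefore
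$$\big(\M^k(w^s)\big)^{1/s}\le(L^{9k+1}w)^{1/s}\le L^{9k+1}w .$$
For $0\le\delta\le\delta_0$ it follows that
$$\frac{\|S^\delta f\|^2_{L^{2,\infty}(w)}}{\int|f|^2(\M^k(w^s))^{1/s}}\ge c^2\,4^{nd}L^{-9k-3}\ge c^2\,2^d .$$
Letting $d\to\infty$ in $\mathcal D$ proves Theorem \ref{main}.

One may take $n$ of order $k\log(2k)$ here. So if \eqref{stein} holds for some small $\delta>0$ with $\mathcal N=\M^k$, then $k\ge c\log(1/\delta)/\log\log(1/\delta)$.

For Theorem \ref{a1}, take $d=1$ and $\delta=0$, and let $n$ be the largest integer with $(C_0n^2)^9\le B$. Proposition \ref{prop} gives $\M w\le Bw$ and an operator norm of at least $c\,2^n$, with $n$ comparable to $B^{1/18}$. This proves Theorem \ref{a1}. We have not tried to optimize the exponent.

\subsection{A fixed $A_1$ weight}
We do not decide whether $S$ is bounded on $L^2(w)$ for each individual weight with $\M w\le Cw$. Theorem \ref{a1} shows only that a bound in terms of $C$, if there is one, grows very fast. Nor do we decide \eqref{stein} with $(\M w^s)^{1/s}$ for large $s$. The construction has the same limitation in both cases: it gains on $n$ diagonal factors, and it needs about $n^2/2$ further factors to keep them in phase.

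\end{document}
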